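\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem*{Mthm}{Main Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}
\newtheorem{eg}{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\TN}{\mathrm{TN}}
\newcommand{\AH}{\mathrm{AH}}
\newcommand{\AHt}{\widetilde{\mathrm{AH}}}

\title[Singularity models on elliptic surfaces]{Singularity models of the K\"ahler--Ricci flow and of cscK metrics on elliptic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all non-flat blow-up limits of the K\"ahler--Ricci flow on a minimal K\"ahler surface of Kodaira dimension one, for every initial metric. We do the same for the constant scalar curvature K\"ahler metrics near the canonical class. The limits are isotrivial ALG spaces, the Taub--NUT space, the Atiyah--Hitchin manifold and its double cover. The singular fibers and the initial areas of their components decide which of them occur, how often, and at which scale.
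\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $(X,\omega_0)$ be a compact minimal K\"ahler surface of Kodaira dimension one, and let $f:X\to B$ be its elliptic fibration. Two canonical families $\omega_\e$ of K\"ahler metrics collapse the fibers as $\e\to0$:
\begin{itemize}
\item[(F)] the solution of the K\"ahler--Ricci flow $\partial_t\omega=-\Ric(\omega)-\omega$, $\omega(0)=\omega_0$, at time $t=\log(1/\e)$;
\item[(C)] the constant scalar curvature K\"ahler (cscK) metric in $2\pi c_1(K_X)+\e[\omega_0]$, which exists for small $\e$ by Jian--Shi--Song \cite{JSS}.
\end{itemize}
In both cases a fiber has area $A\e$, where $A$ is its $\omega_0$-area. Song--Tian \cite{ST1} showed that (F) converges weakly to a canonical metric on $B$. The convergence is smooth away from the singular fibers (see \cite{HLT} and its references) and holds in the Gromov--Hausdorff sense \cite{STZ,LTZ}. Fong--Liu \cite{FL} recently proved Gromov--Hausdorff convergence for (C).

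Finite time singularities of the flow on K\"ahler surfaces are now known to be of Type I \cite{CCHZ,XZ}, so they are modeled on shrinking solitons. At infinite time one has the following.

\begin{thm}[Tosatti--Zhang \cite{TZ}]
Based at a point of a smooth fiber $E$, the rescalings $\e^{-1}\omega_\e$ of \textup{(F)} converge to a flat metric on $E\times\C$. The curvature of \textup{(F)} is unbounded if and only if some singular fiber is not a multiple of a smooth curve.
\end{thm}

This leaves open the problem of identifying the singularity models at the singular fibers, where the curvature concentrates. Fong--Y.~Zhang \cite{FZ} ask more broadly for the precise relation between the singularities of the flow and the algebraic properties of these fibers. The closest result concerns Ricci-flat metrics. It extends the work of Gross--Wilson \cite{GW} on fibers of type $I_1$.

\begin{thm}[Chen--Viaclovsky--Zhang \cite{CVZ}]\label{thm:CVZ}
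Every elliptic K3 surface carries a family of collapsing Ricci-flat K\"ahler metrics with the following rescaled limits: an ALG space at each singular fiber of finite monodromy, $n$ Taub--NUT spaces at each fiber of type $I_n$, and $n$ Taub--NUT and four Eguchi--Hanson spaces at each fiber of type $I_n^*$, $n\ge1$.
\end{thm}

That family is built by gluing, and its K\"ahler classes come out of the construction. Here we solve the problem for (F) and (C), with arbitrary $X$ and $\omega_0$. At fibers of type $I_n^*$ the answer is different from the one in Theorem \ref{thm:CVZ}.

We need some terminology. A \emph{bubble} of a sequence $\omega_j=\omega_{\e_j}$, $\e_j\to0$, is a sequence of points $x_j$ and scales $s_j$ such that $(X,s_j^{-2}\omega_j,x_j)$ converges smoothly to a complete non-flat $4$-manifold. It \emph{lies at} the fiber over $\lim f(x_j)$. Two bubbles are \emph{equivalent} if their scales are comparable and their base points are at distance $O(s_j)$.

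Write $\TN$, $\AH$ and $\AHt$ for the Taub--NUT space, the Atiyah--Hitchin manifold \cite{AH} and its double cover, each scaled so that the circle at infinity has length one. A singular fiber $F$ of type $I_0^*,II,III,IV,II^*,III^*$ or $IV^*$ is the only singular fiber of an isotrivial elliptic surface $Y_F\to\C$. Let $Y(F,\omega_0)$ be the ALG space on $Y_F$ in which each component of $F$ has its $\omega_0$-area (see Appendix \ref{app}). A fiber of type $I_n^*$, $n\geq 1$, is a chain of double curves with two simple components attached at each end. We call an end \emph{balanced} if these two components have the same $\omega_0$-area. Finally put
\begin{equation}
\mu_\nu(\e)=\Big(\frac{4\pi A\,\e}{\nu\log(1/\e)}\Big)^{1/2}.
\end{equation}

\begin{Mthm}
Let $\omega_\e$ be the family \textup{(F)} or \textup{(C)}. Every sequence $\e_j\to0$ has a subsequence with the following pairwise inequivalent bubbles.
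\begin{enumerate}
\item At a fiber $F$ of type $I_0^*,II,III,IV,II^*,III^*$ or $IV^*$: one copy of $Y(F,\omega_0)$, at scale $\e^{1/2}$.
\item At a fiber of type ${}_mI_n$, $m,n\ge1$: one copy of $\TN$ centered at each of the $n$ nodes, at scale $\mu_{mn}(\e)$.
\item At a fiber of type $I_n^*$, $n\ge1$, with $\beta\in\{0,1,2\}$ balanced ends: $n+4-\beta$ copies of $\TN$, $2-\beta$ copies of $\AH$ and $\beta$ copies of $\AHt$, all at scale $\mu_{2n}(\e)$.
\end{enumerate}
Every bubble of any further subsequence is equivalent to one of these. In particular, the limits and their scales do not depend on the sequence.
\end{Mthm}

The proof uses no gluing. We restrict the periods to a neighborhood of a fiber and recognize a bubble from its periods. For non-collapsing K3 surfaces such an identification is carried out by Tazoe \cite{Ta}, using \cite{Ba,Kr}. Our main difficulty is that the bubbles in (2) and (3) have vanishing periods and sit in collapsed regions. We show that the length of the circle of such a bubble is conserved up to the first scale at which a new $2$-cycle appears. The period of that cycle then determines the geometry.

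Several ideas come from earlier work. The description of collapsed hyperk\"ahler limits and the filling of their punctures follow Sun--Zhang \cite{SZ}. Periods of tori swept out by collapsing circles are used for K3 surfaces by Ouyang--Tian \cite{OT}. The picture of Atiyah--Hitchin spaces at the fixed points of an involution is due to Sen \cite{Sen} and was realized on K3 by Foscolo \cite{Fo}.

Section \ref{sec:prelim} collects the results we quote. Section \ref{sec:adm} constructs a bubble decomposition, and Section \ref{sec:main} proves the Main Theorem. Examples and a question follow in Sections \ref{sec:ex} and \ref{sec:disc}. The appendix shows that $Y(F,\omega_0)$ is unique.

\section{Preliminaries}\label{sec:prelim}
We drop the index $j$ and pass to subsequences freely. The symbols $a\lesssim b$, $a\ll b$ and $a\sim b$ mean that $a/b$ is bounded, tends to $0$ and tends to $1$, respectively. We write $a\asymp b$ if $a\lesssim b\lesssim a$. The Euler number is denoted by $e(\cdot)$. The \emph{energy} is $\frac1{8\pi^2}\int|\Rm|^2$, with the norm for which it equals $e$ on a closed Einstein $4$-manifold.

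\subsection{Elliptic fibrations}
Let $\chi\in2\pi c_1(K_X)$ be the pullback of a K\"ahler form on $B$ given by a pluricanonical embedding. Let $\Omega$ be a smooth volume form on $X$ with $i\partial\bar\partial\log\Omega=\chi$.

A small tube around a fiber of multiplicity $m$ has an unramified $m$-fold cover $U$ with a fibration $z:U\to\{|z|<1\}$ whose central fiber $F$ is not multiple. The other fibers are smooth and have $\omega_0$-area $A$. If $m>1$, the original fiber has type ${}_mI_n$ and $F$ has type $I_{mn}$. \emph{All local arguments take place in $U$.} The following facts are part of Kodaira's theory; see \cite[Chapter V]{BHPV} and \cite{He}.

\begin{itemize}
\item[(E1)] There is a nowhere vanishing holomorphic $2$-form $\Theta$ on $U$ such that $\Omega/(\Theta\wedge\bar\Theta)$ is the pullback of a smooth function on $B$.
\item[(E2)] The components of $F$ form a basis of $H_2(U,\Z)$. The class $[F]$ is primitive and spans the radical of the intersection form, which is negative definite modulo $[F]$. If $D$ is a Jordan domain with $0$ in its interior, then $z^{-1}(D)\subset U$ is a homotopy equivalence. If $0\notin\bar D$, then $e(z^{-1}(D))=0$. Moreover $e(X)=\sum e(F)/m$.
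\item[(E3)] Let $T(z)$ be the ratio $\mathrm{area}/\mathrm{systole}^2$ of a flat metric on the fiber over $z\ne0$. It is bounded unless $F$ has type $I_n$ or $I_n^*$ with $n\ge1$. In these two cases put $\nu=n$ and $\nu=2n$, respectively. Then
\[
T(z)=\frac n{2\pi}\log\frac1{|z|}+O(1),\qquad \int_{|z|<R}\Omega\asymp R^{2n/\nu}\log\frac1R\quad(R\to0).
\]
For every type there is $\alpha>0$ such that the preimage of any disc of radius $R$ has $\Omega$-volume $O(R^\alpha)$.
\end{itemize}

\begin{lem}\label{lem:periods}
All periods of $\Theta$ on $U$ vanish. There is $c>0$ such that every $\Sigma\in H_2(U,\Z)$ with $\Sigma^2\ge-4$ satisfies either $\int_\Sigma\omega_\e=0$ or $|\int_\Sigma\omega_\e|\ge c\e$.
\end{lem}
\begin{proof}
Both $\Theta$ and $\chi$ vanish on the components of $F$. This gives the first claim and $\int_\Sigma\omega_\e=\e\int_\Sigma\omega_0$. By (E2), there are finitely many classes with $\Sigma^2\ge-4$ modulo $[F]$. Their $\omega_0$-periods therefore lie in finitely many cosets of $A\Z$.
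\end{proof}

\subsection{Gravitational instantons}
An \emph{instanton} is a complete non-compact non-flat hyperk\"ahler $4$-manifold $(Y,\omega_1,\omega_2,\omega_3)$ of finite energy. The \emph{period} of a $2$-cycle is the vector of integrals of the $\omega_i$. We use the following classification results.

\begin{thm}\label{thm:class}
\leavevmode
\begin{enumerate}
\item \cite{SZ} Every instanton is of type ALE, ALF, ALG, ALG$^*$, ALH or ALH$^*$.
\item \cite{Kr,Mi,CC2} An ALE or ALF instanton has negative definite intersection form. It has a class of square $-2$ with nonzero period, unless it is ALF of type $A_0$, $D_0$ or $D_1$. Up to scale the first two are $\TN$ and $\AH$. In type $D_1$ the group $H_2$ is generated by a class of square $-4$, and if its period vanishes the space is $\AHt$ up to scale.
\item \cite{CC1,CC3,CV} Let $Y$ be of type ALG or ALG$^*$, and suppose that $\omega_2+i\omega_3$ has period zero on the torus at infinity. Then, for the complex structure of $\omega_1$, $Y$ is the complement of a fiber in a rational elliptic surface with a section. The form $\omega_2+i\omega_3$ has a simple pole along that fiber.
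\end{enumerate}
\end{thm}

Some further facts can be read off from the model ends. Except in types ALE and ALF, the end contains a torus of square zero with nonzero period. In types ALH and ALH$^*$ it contains two such tori with linearly independent periods. Unit balls at distance $R$ have volume $\gtrsim1/R$. By the Chern--Gauss--Bonnet formula the energy is at least $1$, and it equals $e(Y)$ unless $Y$ is ALE. We have $e(\TN)=e(\AH)=1$ and $e(\AHt)=2$. The asymptotic cone of $\TN$ is $\R^3$, and that of $\AH$ and $\AHt$ is $\R^3/\pm1$.

We also recall the Gibbons--Hawking ansatz. Let $\xi$ be a nowhere vanishing triholomorphic Killing field on a hyperk\"ahler $4$-manifold, and put $V=|\xi|^{-2}$ and $dx_i=\iota_\xi\omega_i$. The local quotient has the metric $V\sum dx_i^2$, whose scalar curvature vanishes only where $dV=0$. The function $V$ is harmonic both on the $4$-manifold and in the coordinates $x_i$.

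\subsection{Estimates for the two families}
Put $u=\log(\omega_\e^2/\e\Omega)$, so that $\Ric(\omega_\e)=-\chi-i\partial\bar\partial u$.

\begin{thm}[\cite{ST2} for (F); \cite{GJSS} and {\cite[Section 3]{FL}} for (C)]\label{thm:est}
The functions $u$, $|\nabla u|$, $\operatorname{tr}_{\omega_\e}\chi$ and the scalar curvature are bounded on $X$, uniformly as $\e\to0$.
\end{thm}

The volume is $O(\e)$ and $c_1(X)^2=0$. Hence Chern--Weil theory gives $\int|\Ric|^2=O(\e)$, and
\begin{equation}\label{eq:energy}
\text{the energy of }(X,\omega_\e)\text{ tends to }e(X).
\end{equation}

\section{Bubble decomposition}\label{sec:adm}
\subsection{Admissible sequences}
For a metric in either family, define
\[
K=\max\{\e^{-1},\sup_X|\Rm|\},\qquad\rho=K^{-1/10},
\]
\[
r(x)=\min\Big\{\rho,\ \inf_y\big(d(x,y)+|\Rm|^{-1/2}(y)\big)\Big\}.
\]
The function $r$ is $1$-Lipschitz and $|\Rm|\le r^{-2}$. The \emph{chart} at $x$ is the ball of radius $r(x)/10$ in $T_xX$, with the structures pulled back by $\exp_x$.

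\begin{dfn}
A sequence $\omega_{\e_j}$ with $\e_j\to0$ is \emph{admissible} if $|\nabla^k\Rm|\lesssim r^{-2-k}$ and $|\nabla^{k+1}u|\lesssim r^{-k}$ on $X$ for every $k\ge0$.
\end{dfn}

A local coordinate of $B$ is a holomorphic function with bounded gradient, by Theorem \ref{thm:est}. Given the curvature bounds, elliptic estimates in a chart show that its $(k+1)$-st derivatives are $O(r^{-k})$. Thus admissible sequences satisfy
\begin{equation}\label{eq:almostHK}
|\nabla^k\Ric|\lesssim r^{-1-k},\qquad|\nabla^{k+1}\Theta|\lesssim r^{-k}|\Theta|.
\end{equation}
For the second estimate, use $\nabla\Theta=\partial\log|\Theta|^2\otimes\Theta$ and (E1). Estimates of the first kind for flows with bounded scalar curvature go back to \cite{Wa,BZ}.

\begin{lem}\label{lem:adm}
Every sequence in \textup{(C)} is admissible. A sequence of times $t_j\to\infty$ in \textup{(F)} is admissible if $K(t)\le K(t_j)^3$ for all $t\le t_j$.
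\end{lem}
\begin{proof}
In case (C), the function $\operatorname{tr}_\omega(i\partial\bar\partial u+\chi)$ is a bounded constant. Rescale the chart at $x$ to unit size and use harmonic coordinates. The function $(u-u(x))/r(x)$ is bounded there. We apply Schauder estimates in turn to the base coordinate, to this function, and to the metric through $\Ric=-\chi-i\partial\bar\partial u$. Iteration gives the claim.

In case (F), fix $K=K(t_j)$ and $\rho=K^{-1/10}$, and use this $\rho$ to define $r(x,t)$ for $t\le t_j$. Then $r\ge K^{-3/2}$, and $r\equiv\rho$ for $t\le1$. Let $t'\le t_j$ be maximal such that $r$ is $\rho^{-1/2}$-Lipschitz in time on $[0,t']$.

Let $1\le t\le t'$ and $r=r(x,t)$. Then $|\Rm|\le16r^{-2}$ on $B_t(x,r/2)\times[t-r^2,t]$, so Shi's estimates bound the derivatives of the curvature. Moreover
\[
\partial_tu=\operatorname{tr}_\omega(i\partial\bar\partial u+\chi)-1,
\]
and the right side is bounded. So $u$ has oscillation $O(r)$ on this set, and parabolic Schauder estimates in the chart bound its derivatives. This proves the required estimates up to time $t'$.

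Suppose $t'<t_j$. By continuity, $|\Ric|\le C/r$ and $|\nabla^2\Ric|\le C/r^3$ hold slightly beyond $t'$. At such a time let $r(x)<\rho$, and let $y$ attain the infimum defining $r(x)$. Then $r(y)=|\Rm|^{-1/2}(y)$, and $r=r(y)+s$ at arclength $s$ on a minimal geodesic from $y$ to $x$. Since $|\partial_t\Rm|\le Cr^{-3}$, the time derivative of $|\Rm|^{-1/2}(y)$ is bounded. The time derivative of the length of this fixed curve is at most
\[
\int\frac{C\,ds}{r(y)+s}\le C\log K
\]
in absolute value. The sum of the two quantities touches the locally Lipschitz function $r(x,\cdot)$ from above. Hence $|\partial_tr|\le C\log K\ll\rho^{-1/2}$ almost everywhere, which contradicts the maximality of $t'$.
\end{proof}

For the rest of this section we fix an admissible sequence.

\subsection{Collapse with bounded curvature}
Let $s\lesssim r(x)$, rescale lengths by $1/s$, and multiply $\Theta$ by a positive constant so that $\Theta\wedge\bar\Theta=2\omega^2$ at $x$. By \eqref{eq:almostHK}, the triple $(\omega,\operatorname{Re}\Theta,\operatorname{Im}\Theta)$ converges smoothly in the chart to a hyperk\"ahler triple. By Fukaya \cite{Fu2}, the pseudogroups of local deck transformations converge to a local Lie group $\Gamma$ of triholomorphic isometries, and the Gromov--Hausdorff limit is locally the quotient by $\Gamma$.

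As in \cite{SZ}, the action of $\Gamma$ is free. Indeed, at a fixed point of $\gamma\neq1$ the differential would lie in $\mathrm{SU}(2)\setminus\{1\}$. The fixed point would be nondegenerate, so the approximating deck transformations would have fixed points too, which is impossible. Thus the limit is a manifold, and the nonzero Killing fields of $\Gamma$ have no zeros.

The multiplicity of $\exp_x$ on a ball of radius $s$ is $\lesssim s^4/\vol B(x,s)$. So the monotonicity formula in the chart shows that every fiber $E$ through $x$ satisfies
\begin{equation}\label{eq:area}
\operatorname{area}(E\cap B(x,s))\gtrsim s^{-2}\vol B(x,s)\qquad(s\le r(x)/100).
\end{equation}

The next lemma is a variant of known rigidity statements for collapsed almost Ricci-flat $4$-manifolds; compare \cite{Lo,SZ}.

\begin{lem}\label{lem:liouville}
Let $Z$ be a complete connected Riemannian orbifold. Suppose that each uniformizing chart is the quotient of a hyperk\"ahler $4$-manifold by a nonzero Lie algebra of triholomorphic Killing fields acting freely, and that these data are locally isomorphic on overlaps. Then the Killing fields are parallel and the $4$-manifolds are flat.
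\end{lem}
\begin{proof}
For a nonzero field $\xi$ put $\psi=\log|\xi|^{-2}$ and $Q_\xi=|\nabla\psi|^2$. As $|\xi|^{-2}$ is harmonic, $\Delta\psi=-Q_\xi$. Bochner's formula gives
\[
\tfrac12\Delta Q_\xi\ge\tfrac14Q_\xi^2-\langle\nabla\psi,\nabla Q_\xi\rangle .
\]
The function $Q=\max_\xi Q_\xi$ is continuous on $Z$. Let $d$ be the distance from a point of $Z$. Minimal geodesics lift horizontally through chains of Ricci-flat charts, so the lift of $d$ satisfies $\Delta d\le3/d$ in the barrier sense. At a maximum of $(R^2-d^2)^2Q$ on $\{d\le R\}$, choose $\xi$ with $Q_\xi=Q$. The Cheng--Yau computation for $Q_\xi$ at that point gives $Q\le CR^{-2}$ on $\{d\le R/2\}$. Hence $Q=0$, so $|\xi|$ is constant and $\nabla\xi=0$. Applying the three complex structures to $\xi$ gives a parallel frame.
\end{proof}

Let $\ell(x)$ denote the length of the shortest geodesic loop at $x$.

\begin{lem}\label{lem:three}
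Suppose that the limit at $x$ and scale $s\lesssim r(x)$ has dimension three, and let $\xi$ generate $\Gamma$. Then near $x$ the deck transformations are the powers of a single element $\gamma$. The function $\ell/\ell(x)$ converges smoothly to $|\xi|/|\xi(x)|$, and
\begin{equation}\label{eq:loop}
s^2|\Delta\log\ell|\lesssim s^2|\nabla\log\ell|^2+\ell/s+s .
\end{equation}
\end{lem}
\begin{proof}
By the fibration theorem \cite{Fu1,CFG}, a neighborhood of $x$ is a circle bundle over a ball. This gives $\gamma$, which tends to the identity. In the rescaled chart put $v(y)=\exp_y^{-1}(\gamma y)$, so that $|v|=\ell/s$. Let $\kappa=|v(x)|+|\nabla v(x)|$.

An isometry solves a second order system which determines it from its $1$-jet, so $\|v\|_{C^k}\lesssim\kappa$ for each $k$. Since $\gamma$ preserves the metric, $\omega$ and $\Theta$, their Lie derivatives along $v$ are $O(\kappa^2)$ in $C^k$. Thus $v/\kappa$ converges to a nonzero Killing field. Its flow is a limit of powers of $\gamma$, so it is a multiple of $\xi$. In particular it has no zeros, and $\kappa\asymp\ell/s$.

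Now use \eqref{eq:almostHK}. Up to errors $O(\ell/s+s)$, the field $v'=v/\kappa$ satisfies $\Delta v'=0$, and $\nabla v'$ lies in $\mathfrak{su}(2)$. Elements of $\mathfrak{su}(2)$ are multiples of orthogonal matrices, so $|\nabla v'|\lesssim|\nabla|v'||$ up to the same error. Computing $\Delta\log|v'|$ gives \eqref{eq:loop}.
\end{proof}

\subsection{Extraction of bubbles}
\begin{prop}\label{prop:decomp}
There are finitely many points $p$, with scales $\lambda_p=r(p)\ll\rho$, such that $d(p,q)\gg\lambda_p+\lambda_q$ for $p\neq q$ and
\begin{equation}\label{eq:r}
r(x)\gtrsim\min\Big\{\rho,\ \min_p\big(\lambda_p+d(x,p)\big)\Big\}\quad\text{on }X.
\end{equation}
Each $(U,\lambda_p^{-2}\omega,p)$ converges smoothly to an instanton $Y_p$, and $\lambda_p^2\lesssim\e$.
\end{prop}
\begin{proof}
Suppose some points have been chosen and \eqref{eq:r} fails. Let $D\gg r(x)$ be its right side at a bad point $x$, and put $N=(D/r(x))^{1/2}$. Starting from $y=x$, move to a point $y'\in B(y,Nr(y))$ with $r(y')<r(y)/2$ as long as one exists. We stop at a point $q$ with $d(x,q)\le2Nr(x)\ll D$ and $r\ge r(q)/2$ on $B(q,Nr(q))$. The earlier points have the same property, so $d(x,p)\gg\lambda_p$ for each of them. Hence $q$ is separated from them as required.

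At scale $\lambda_q$ the curvature is bounded on larger and larger balls about $q$, and it is at least $1$ somewhere in the closed unit ball. By Lemma \ref{lem:liouville} there is no collapse. The limit is therefore an instanton, by \eqref{eq:energy}. It uses energy at least $1/m$ in $X$, so the process stops. Finally, \eqref{eq:area} at scale $\lambda_p$ gives $\lambda_p^2\lesssim\e$.
\end{proof}

In $U$ we take all lifts of these points, keeping only one from any group of lifts at mutual distance $O(\lambda_p)$. We call $p$ \emph{large} if $\lambda_p^2\asymp\e$ and \emph{small} if $\lambda_p^2\ll\e$.

\section{Main result}\label{sec:main}
\textbf{Setting}: In Sections \ref{sec:large}--\ref{sec:small} we fix an admissible sequence, the points of Proposition \ref{prop:decomp}, and a fiber $F\subset U$ to which some of them converge. By Theorem \ref{thm:est}, balls of radius $o(1)$ about these points lie in $U$.

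\subsection{Geometry of the large bubbles}\label{sec:large}
\begin{prop}\label{prop:large}
If $p$ is large, then $F$ has one of the types in part \textup{(1)} of the Main Theorem, and $(U,\e^{-1}\omega,p)$ converges to $Y(F,\omega_0)$. This space has energy $e(F)$.
\end{prop}
\begin{proof}
Let $Y$ be the limit. By Lemma \ref{lem:periods}, $\omega_2+i\omega_3$ has no periods on $Y$. This excludes the types ALH and ALH$^*$.

The fibers of $z$ are connected and have rescaled area $A$. Since $\sum1/R$ diverges, \eqref{eq:area} shows that fibers meeting a given ball stay in a fixed larger ball. By Bishop's theorem they subconverge to compact connected curves in $Y$ of area $A$ and square zero. So $Y$ is not ALE or ALF. Theorem \ref{thm:class}(3) now gives a proper elliptic fibration $\pi:Y\to\C$ with a section.

A limit of fibers of $z$ through a point of a smooth fiber of $\pi$ is a multiple of that fiber. The multiplicity is one because $[F]$ is primitive, so the convergence is smooth. Hence the holomorphic line fields $\ker dz$ converge smoothly to $\ker d\pi$ away from the singular fibers of $\pi$.

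Let $\Delta\subset\C$ be a disc with no critical value on its boundary. The fibers of $z$ through a section over $\partial\Delta$ sweep out a hypersurface converging to $\pi^{-1}(\partial\Delta)$. It bounds a region $z^{-1}(D)$ isotopic to $\pi^{-1}(\Delta)$, where $D$ is a Jordan domain. If $\Delta$ contains a critical value, this region has positive Euler number, so $0\in D$. Disjoint discs give disjoint regions, and $e(Y)>0$. Hence $\pi$ has exactly one singular fiber $F'$, and $F'$ has the same monodromy as $F$.

The period map of $\pi$ is a holomorphic map from the universal cover of $\C^*$ to the upper half plane, so it is constant. Thus the monodromy is finite, and $F$ and $F'$ have the same type. The smooth fibers of $\pi$ are limits of fibers over points $z\to0$. Therefore $Y\cong Y_F$, and $e(Y)=e(F)$.

We have obtained an isometry $H_2(U,\Z)\cong H_2(Y,\Z)$ which carries $[\omega_0]$ to $[\omega_1]$ in the limit. Suppose $F$ is reducible. Its components converge to effective cycles, so in the two bases of components the isometry has nonnegative entries. A component of $F'$ corresponds to a root of the affine root lattice $H_2(U,\Z)$ with positive area, hence to a positive root. So the inverse also has nonnegative entries, and the matrix is a permutation. Corresponding components therefore have equal areas. In type $I_0^*$ the double component converges smoothly, so the cross-ratio of its four special points is preserved. Proposition \ref{prop:unique} now identifies $Y$.
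\end{proof}

\subsection{Necks around the small bubbles}
Let $p$ be small. By Lemma \ref{lem:periods}, every class of square at least $-4$ in $Y_p$ has period zero. By Theorem \ref{thm:class} and the facts following it,
\begin{equation}
Y_p\text{ is }\TN,\ \AH\text{ or }\AHt\text{ up to scale.}
\end{equation}
Let $\ell_p$ be $\lambda_p$ times the length of the circle at infinity of $Y_p$. Let $C_p$ be the asymptotic cone of $Y_p$, and let $\delta_p(s)$ be the pointed Gromov--Hausdorff distance from $(U,s^{-2}\omega,p)$ to $(C_p,0)$.

Given $\eta>0$, fix $\Lambda$ so large that $Y_p$ is $\eta/2$-close to $C_p$ at all scales at least $\Lambda$. Define $\sigma_p$ to be the largest number such that
\[
\sigma_p\le\rho,\qquad\sigma_p\le d(p,q)\ \text{ for all }q\ne p,\qquad\delta_p\le\eta\ \text{ on }[\Lambda\lambda_p,\sigma_p].
\]
Then $\sigma_p\gg\lambda_p$. Put $d=d(p,\cdot)$, $s_-=\Lambda\lambda_p$ and $s_+=\sigma_p/2$. The \emph{neck} is the set $\{s_-\le d\le s_+\}$. On it $r\gtrsim d$, by \eqref{eq:r}, with a constant independent of $\eta$.

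The next lemma says that the length of the circle is conserved along the neck.

\begin{lem}\label{lem:neck}
If $\eta$ is small enough, then $\ell\asymp\ell_p$ on the neck. At points of the neck with $d\gg\lambda_p$,
\[
|\log(\ell/\ell_p)|\le C(d/\sigma_p)^{1/2}+o(1).
\]
\end{lem}
\begin{proof}
Put $\theta=d\,|\nabla\log\ell|$ and $w=(s_-/d)^{1/2}+(d/s_+)^{1/2}$. If $\eta\to0$ along a diagonal sequence, the limits at points of the neck are flat and three-dimensional, so $|\xi|$ is constant. By Lemma \ref{lem:three}, $\theta$ and $\ell/d$ are therefore as small as we wish when $\eta$ is small and $j$ is large. Integrating $\theta\le1/4$ along geodesics from $p$ gives $\ell\le s_-(d/s_-)^{1/4}$. Hence $\ell/d+d\le w$.

We claim that there are $N$, $\eta$ and $C_0$ such that, for large $j$,
\begin{equation}\label{eq:three}
\theta(x)\le\tfrac12N^{-1/2}\theta^*+C_0w(x),\qquad\theta^*=\sup_{d(x)/N\le d\le Nd(x)}\theta,
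\end{equation}
whenever $Ns_-\le d(x)\le s_+/N$. Fix $N$, and suppose this fails along a diagonal sequence with $\eta\to0$ and $C_0\to\infty$. Then $w(x)\ll\theta^*\ll1$. Rescale by $d(x)$. By \eqref{eq:loop}, the functions $\log(\ell/\ell(x))/\theta^*$ converge in $C^1$, in the charts, to a harmonic function $h$. After lifting to a double cover if necessary, $h$ is defined on $\{1/N<|y|<N\}\subset\R^3$. It satisfies $|y||\nabla h|\le1$, and $|\nabla h|\ge\frac12N^{-1/2}$ at some point of the unit sphere.

In the expansion of $h$ in spherical harmonics, every nonconstant term has degree at least $1$ or at most $-1$. Hence $|\nabla h|\le C/N$ on the unit sphere, with $C$ universal. This is a contradiction for large $N$, and the claim follows.

Let $M$ be the maximum of $\theta/w$ on the neck. If it is attained where \eqref{eq:three} applies, then $M\le M/2+C_0$. Otherwise $M\le N^{1/2}$. So $\theta\lesssim w$. Now integrate $\theta/d$ along geodesics from $p$, starting at distance $R\lambda_p$. There $\ell/\ell_p$ is close to $1$ for large $R$, by the asymptotics of $Y_p$.
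\end{proof}

From now on $\eta$ is fixed and small.

\begin{lem}\label{lem:short}
We have $\sigma_p\le\lambda_p^{9/10}$ for large $j$.
\end{lem}
\begin{proof}
Suppose not. Write $\lambda=\lambda_p$ and $M(s)=\sup_{B(p,s)}|z-z(p)|$. Since $\vol B(p,\lambda)\gtrsim\lambda^4$ and $\omega^2\lesssim\Omega$, (E3) gives $M(\lambda)\ge\lambda^C$. Also $M\le2$. By the pigeonhole principle there is $s\in[\lambda^{19/20},\lambda^{9/10}/100]$ with $M(8s)\lesssim M(s)$.

In the charts over $\{s/2<d<4s\}$, the functions $\tilde z=(z-z(p))/M(s)$ converge to a holomorphic function. This limit is not constant. Otherwise the constant would have modulus one, and the maximum principle on $B(p,s)$ would contradict $\tilde z(p)=0$.

So some rescaled chart contains a box of fixed size with coordinates $(\tilde z,\tau)$, where $\partial_\tau$ is the Hamiltonian field of $\tilde z$ for the normalized $\Theta$. The flow of $\partial_\tau$ identifies each smooth fiber with $\C$ modulo a lattice. The deck transformation $\gamma$ preserves $\tilde z$ and $\partial_\tau$. Hence it translates $\tau$ by a lattice vector $\tau_0(\tilde z)$ with $|\tau_0|\asymp\ell/s$. By Lemma \ref{lem:three}, all lattice vectors in a disc of fixed radius are multiples of $\tau_0$. Therefore
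\[
T(z)\gtrsim s/\ell\gtrsim\lambda^{-1/20}
\]
on the box. By (E3), $|z|\le\exp(-c\lambda^{-1/20})$ there. But the oscillation of $z$ on the box is $\asymp M(s)\ge\lambda^C$, a contradiction.
\end{proof}

\subsection{Geometry of the small bubbles}\label{sec:small}
Choose a small point $p$ at $F$ for which $\sigma=\sigma_p$ is minimal.

\begin{prop}\label{prop:small}
Suppose that $\sigma\ll\rho$ and that no large point is within distance $O(\sigma)$ of $p$. Let $S$ be the set of small points within distance $O(\sigma)$ of $p$. Then $F$ has type $I_n$ or $I_n^*$ with $n\ge1$, and
\[
\sum_{q\in S}e(Y_q)=e(F),\qquad\ell_q\sim\mu_\nu(\e)\quad(q\in S),\qquad\sigma\ell_p\asymp\e .
\]
In type $I_n$ every $Y_q$, $q\in S$, is Taub--NUT. In type $I_n^*$ all but exactly two are.
\end{prop}
\begin{proof}
\textbf{Step 1: the limit at scale $\sigma$ is flat.}
The points of $S$ are at mutual distance at least $\sigma$, and their necks reach the scale $\sigma/2$. Away from them the rescaled curvature is locally bounded, by \eqref{eq:r}. So $(U,\sigma^{-2}\omega,p)$ converges to a proper length space $Z$, in which we regard $S$ as a finite subset. The complement $Z\setminus S$ is a $3$-manifold.

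Since $\eta$ is small, each small annulus about $q\in S$ is $C^1$-close, after scaling, to an annulus in $C_q$. Patching these annuli shows that a punctured neighborhood of $q$ is $(0,1)\times S^2$ if $Y_q$ is Taub--NUT, and $(0,1)\times\R P^2$ otherwise. In particular $Z\setminus S$ is connected.

Normalize $\xi$, up to sign, by $|\xi|=\lim\ell/\ell_p$. Then $Z\setminus S$ has the metric $V\sum dx_i^2$, where the coframe $dx$ is defined up to a common sign. By Lemma \ref{lem:neck}, $V$ has a positive finite limit at each $q\in S$, and the limit at $p$ is $1$.

On the universal cover of a punctured neighborhood of $q$, the map $x=(x_1,x_2,x_3)$ is single valued. The cross-sections shrink to a point, so we can arrange $x\to0$ at $q$. A shortest path to $q$ for the flat metric $\sum dx_i^2$ develops to a straight segment. Hence $|x|$ is the flat distance to $q$. So $x$ is a proper local isometry onto a punctured ball of $\R^3$, and thus an isometry. The deck involution, if there is one, acts by $-1$. The bounded harmonic function $V$ extends across the origin.

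The Gibbons--Hawking ansatz over these balls lets us apply Lemma \ref{lem:liouville} to all of $Z$. We get $V\equiv1$. Hence
\[
Z=\R^3/G,\qquad\ell_q\sim\ell_p\quad(q\in S),
\]
where $G$ is a discrete group of translations and point reflections. The orbifold points are exactly those $q\in S$ for which $Y_q$ is not Taub--NUT.

\textbf{Step 2: cycles.}
Outside compact cores of the bubbles, the local circle fibrations patch to a circle bundle \cite{CFG}. The circles over a path $c$ in $Z\setminus S$ form a cylinder. By Lemma \ref{lem:three}, the integral of $(\omega,\operatorname{Re}\Theta,\operatorname{Im}\Theta)$ over it is
\begin{equation}\label{eq:period}
\pm\,\ell_p\sigma\Big(\int_cdx+o(1)\Big).
\end{equation}
If $c$ ends radially at a Taub--NUT point, we continue the cylinder through the neck and cap it with the disc over a ray in the bubble. The part within distance $\delta\sigma$ of that point has area $O(\delta\ell_p\sigma)$, by Lemma \ref{lem:neck}. So \eqref{eq:period} still holds.

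A path in dimension three can be pushed off itself, and the discs over two rays in $\TN$ have intersection number $-1$. We thus obtain three kinds of classes in $H_2(U,\Z)$:
\begin{itemize}
\item a loop representing a nonzero translation in $G$ gives a torus of square $0$;
\item a path joining two distinct Taub--NUT points gives a class of square $-2$;
\item a loop at a Taub--NUT point representing a reflection gives a class of square $-4$, because the circle returns with reversed orientation and the two caps add up.
\end{itemize}
In each case $\int_cdx\ne0$. By Lemma \ref{lem:periods}, this vector is parallel to the $x_1$-axis, and
\begin{equation}\label{eq:lower}
\ell_p\sigma\gtrsim\e
\end{equation}
as soon as one such class exists. If none existed, $S$ would be $\{p\}$ and $(Z,p)$ would be $(C_p,0)$. This contradicts the maximality in the definition of $\sigma_p$. So \eqref{eq:lower} holds.

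\textbf{Step 3: the fibers.}
The charts over compact subsets of $Z\setminus S$ have multiplicity $O(\sigma/\ell_p)$. By \eqref{eq:lower}, the lifts of the fibers of $z$ have bounded rescaled area. They subconverge to analytic cycles invariant under $\xi$, that is, to sums of level sets of $x_2+ix_3$. So a sequence of fibers converges in $Z\setminus S$ to a union of lines in the $x_1$-direction, of total length at most $\lim A\e/\ell_p\sigma<\infty$.

Take fibers through a point whose line misses $S$. That line must close up, so $G$ contains a translation. By Step 2 the translations in $G$ are generated by a single vector $(L,0,0)$. Hence
\[
Z=(\R/L\Z)\times\C\qquad\text{or}\qquad Z=\big((\R/L\Z)\times\C\big)/\pm1 .
\]
Fibers are connected. So if a limit of fibers meets a circle $\{x_2+ix_3=\mathrm{const}\}$ which misses $S$, it is supported on that circle. The fibers are then homologous to a multiple of the torus over the circle. The multiple is one, because $[F]$ is primitive. Thus
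\[
A\e\sim L\ell_p\sigma,
\]
and the fibers converge with multiplicity one, hence smoothly, in the charts.

In the rescaled metric these fibers have bounded diameter and Gauss curvature tending to zero. The Laplacian of the logarithm of the conformal factor to a flat metric is the Gauss curvature, so the oscillation of this logarithm tends to zero. The systole of these fibers is $\sim\ell_p$. Therefore they satisfy
\begin{equation}\label{eq:T}
T(z)\sim T_0:=A\e/\ell_p^2\to\infty .
\end{equation}

\textbf{Step 4: the singular fiber.}
Fix $R$ so large that $|x_2+ix_3|<R/2$ on $S$. Lift the closed curve $\{x_1=0,\ |x_2+ix_3|=R\}$ to an almost horizontal closed curve in $U$. By Step 3, the fibers through it sweep out a hypersurface which converges in the charts to $\{|x_2+ix_3|=R\}$. It bounds a region $W=z^{-1}(D)$, with $D$ a Jordan domain.

The region $W$ consists of a circle bundle and the cores of the bubbles. Hence $e(W)=\sum_Se(Y_q)>0$. By (E2), $0\in D$ and $e(F)=e(W)$. By \eqref{eq:T} and (E3), $F$ has type $I_n$ or $I_n^*$ with $n\ge1$. The monodromy along $\partial D$ fixes the class of the short circle if $G$ has no reflection, and reverses it otherwise. So the first form of $Z$ occurs for $I_n$. The second, which has two orbifold points, occurs for $I_n^*$.

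\textbf{Step 5: the scale.}
We compute the volume of $W$ in two ways. First, $\vol W\asymp\ell_p\sigma^3\asymp\e^2T_0$. Second, \eqref{eq:T} and (E3) give $\log(1/|z|)\sim2\pi T_0/n$ uniformly on $\partial D$. Since $0\in D$ and $\omega^2\asymp\e\Omega$, (E3) yields
\[
\log\vol W=\log\e-\frac{4\pi}{\nu}T_0\,(1+o(1)).
\]
Comparing the two gives $T_0\sim\frac\nu{4\pi}\log(1/\e)$, that is, $\ell_p\sim\mu_\nu(\e)$.
\end{proof}

\begin{prop}\label{prop:star}
In Proposition \ref{prop:small}, let $F$ have type $I_n^*$ with $\beta$ balanced ends. Then exactly $\beta$ of the $Y_q$ are $\AHt$, and exactly $n+4-\beta$ are Taub--NUT.
\end{prop}
\begin{proof}
Put $k=n+4\ge5$, and let $b\le2$ be the number of copies of $\AHt$. Since $e(F)=n+6$, there are $k-b$ Taub--NUT points. We must show $b=\beta$.

Write $H_2(U,\Z)=D_k\oplus\Z F$, where $D_k=\{\sum c_ie_i:c_i\in\Z,\ \sum c_i\text{ even}\}$ and $e_i\cdot e_l=-\delta_{il}$. We can do this so that the components of $F$ are
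\[
e_2\pm e_1;\qquad e_3-e_2,\ \dots,\ e_{k-1}-e_{k-2};\qquad e_k-e_{k-1},\ \ F-e_k-e_{k-1}.
\]
Let $a_i$ be the $\omega_0$-period of $e_i$. Positivity of the areas means
\[
|a_1|<a_2<\dots<a_{k-1}<A/2-|a_k-A/2| .
\]
So $2a_i\in A\Z$ only if $i=1$ and $a_1=0$, or $i=k$ and $a_k=A/2$. These are the conditions for the two ends to be balanced. Hence
\begin{equation}\label{eq:beta}
\beta=\#\{i:2a_i\in A\Z\}.
\end{equation}

For each Taub--NUT point $q$, choose a loop which runs from $q$ to $\{|x_2+ix_3|=R\}$, follows a loop there representing a reflection, and returns along the same path. Let $\Sigma_q\in H_2(W,\Z)=H_2(U,\Z)$ be the class of square $-4$ that it defines. In $H_2(W,\partial W)$ it is twice the class of a disc, so it has even intersection with every class. Thus $\Sigma_q/2$ is, modulo $F$, a vector of square $-1$ in the dual lattice of $D_k$. As $k\ge5$, this forces $\Sigma_q\equiv\pm2e_i$ for some $i$.

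For each copy of $\AHt$, let $\Sigma_q$ generate its second homology. The $k$ classes $\Sigma_q$ have disjoint representatives, so they are orthogonal. The $b$ classes just added therefore lie, modulo $F$, in the span of the $b\le2$ unused vectors $e_i$. They have square $-4$, so they too are of the form $\pm2e_i$. Each index $i$ thus belongs to exactly one $\Sigma_q$.

For $\AHt$ the period of $\Sigma_q$ is zero by Lemma \ref{lem:periods}, so $2a_i\in A\Z$. For a Taub--NUT point with lift $y\in\R^3$, the loop has $\int dx=gy-y=(v,0,0)$ for a reflection $g\in G$. Here $v\notin L\Z$, since no reflection in $G$ fixes $y$. By \eqref{eq:period} and $A\e\sim L\ell_p\sigma$, the $\omega_0$-period of $\Sigma_q$ tends to $\pm Av/L$. So $2a_i\notin A\Z$. Now \eqref{eq:beta} gives $b=\beta$.
\end{proof}

\subsection{Proof of the Main Theorem}
\begin{proof}
\textbf{Every sequence is admissible}: We first show that an admissible sequence has $K\le\e^{-2}$ for large $j$. Otherwise, \eqref{eq:r} at a maximum of $|\Rm|$ gives a small point $q$ with $\lambda_q\lesssim K^{-1/2}$. At its fiber, Lemma \ref{lem:short} gives $\sigma\lesssim K^{-9/20}$. Hence $\sigma\ll\rho$ and $\sigma^2\ll\e$. Large points are at distance $\gg\e^{1/2}$ from all other points, so Proposition \ref{prop:small} applies. It gives $\e\asymp\sigma\ell_p\ll\sigma^2$, a contradiction.

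For the flow it follows that $e^{-2t}K(t)$ is bounded. If it were not, we could choose times $t_j$ at which it tends to infinity and equals its maximum over $[0,t_j]$. These times are admissible by Lemma \ref{lem:adm}, contrary to what we just proved. So $K(t')\le Ce^{2t}\le K(t)^3$ for $t'\le t$ and $t$ large. By Lemma \ref{lem:adm}, every sequence is admissible. In both families we now have $\rho\ge\e^{1/5}$, and $\sigma_p\le\e^{9/20}\ll\rho$ for all small points.

\textbf{The list of bubbles}: If $F$ is singular, it contains a rational curve, of area $O(\e)$. As in \cite{TZ}, the Gauss--Bonnet theorem on its normalization gives a point with $|\Rm|\gtrsim1/\e$. By \eqref{eq:r}, some point of Proposition \ref{prop:decomp} converges to $F$. If one such point is large, Proposition \ref{prop:large} applies. If all are small, Proposition \ref{prop:small} applies. The type of $F$ therefore decides which case occurs.

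In either case we have found bubbles of total energy $e(F)$ in $U$, which account for energy $e(F)/m$ in $X$. By (E2) and \eqref{eq:energy}, they exhaust the energy. So Proposition \ref{prop:decomp} has no other points. More generally, a bubble inequivalent to all of these would carry a positive amount of additional energy, so none exists.

Part (1) now follows from Proposition \ref{prop:large}, and part (3) from Propositions \ref{prop:small} and \ref{prop:star}. If $F$ has type $I_\nu$, we have exactly $\nu$ copies of $\TN$ in $U$, at scale $\mu=\mu_\nu(\e)$. It remains to locate them.

\textbf{The nodes}: Let $\zeta$ be the holomorphic vector field on $U$ which is tangent to the fibers and whose flow runs once around the vanishing cycle in unit time. It is the $\Theta$-Hamiltonian field of a function of $z$. It vanishes at each node, where its linearization has eigenvalues $\pm2\pi i$. By Step 3 above, $|\zeta|\lesssim\mu$ on $\partial W$.

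By \eqref{eq:almostHK} and \eqref{eq:r} we have $|\Ric|\lesssim1/\mu\ll\sigma^{-2}$, and hence $\Delta|\zeta|^2\ge-C|\zeta|^2/\mu$. Choose a point $o$ with $d_o=d(o,\cdot)\asymp\sigma$ on $W$. Laplacian comparison gives $\Delta d_o^{-3}\gtrsim\sigma^{-5}$ on $W$ in the barrier sense. So
\[
|\zeta|^2+C'\sigma^5\mu^{-1}\big(\sup_W|\zeta|^2\big)\,d_o^{-3}
\]
is subharmonic. As $\sigma^2\ll\mu$, we obtain $\sup_W|\zeta|\lesssim\mu$. This holds for every large fixed $R$ in Step 4.

At a node $|\nabla\zeta|\ge1$, so interior estimates force $r\lesssim\mu$ there. By \eqref{eq:r}, each node is within $O(\mu)$ of a point of $S$. On the corresponding bubble, $\zeta$ converges to a nonzero bounded holomorphic field preserving $\omega_2+i\omega_3$. Its Hamiltonian is holomorphic and has at most linear growth.

Now $\TN=\C^2$, where $w_1w_2$ grows linearly and $w_1$, $w_2$ grow exponentially along the two halves of the $x_1$-axis \cite{Le}. Decomposing under the circle action shows that the Hamiltonian is an affine function of $w_1w_2$. So the limit field has a single zero, which is nondegenerate and lies at the center. Hence each bubble contains at most one node, and that node converges to its center. There are $\nu$ nodes and $\nu$ bubbles, so they correspond bijectively.

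Finally, for a fiber of type ${}_mI_n$ we have $\nu=mn$. The deck group of $U$ permutes the nodes freely, and hence the bubbles. This proves part (2).
\end{proof}

\section{Examples}\label{sec:ex}
\subsection{Dependence on the initial class}
Suppose that $X$ is projective and $f$ has a section. Then any positive areas for the components of the fibers, with a common total $A$, are realized by a K\"ahler class. Indeed, some real combination of the section and the components has these degrees. It is relatively ample, so it becomes ample after adding a large multiple of a fiber.

\begin{eg}
Let $C$ be a hyperelliptic curve of genus $g\ge2$, let $E$ be an elliptic curve, and let $X$ be the minimal resolution of $(C\times E)/\pm1$. There are $2g+2$ fibers of type $I_0^*$. The metric $e^t\omega(t)$ is the unnormalized K\"ahler--Ricci flow at time $e^t-1$. So near each of these fibers the unnormalized flow converges, without rescaling, to an ALG space. Every choice of the five areas occurs.
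\end{eg}

\begin{eg}
Take a rational elliptic surface with twelve nodal fibers. Let $X$ be its quadratic twist at four points, exactly one of which lies under a nodal fiber. Then $e(X)=36$, the Kodaira dimension is one, and there is one fiber of type $I_1^*$. For a general initial class its bubbles are five copies of $\TN$ and two of $\AH$. On each of two hyperplanes in the K\"ahler cone, one $\TN$ and one $\AH$ are replaced by one $\AHt$. So the topology of the singularity models depends on the initial metric.
\end{eg}

\subsection{Comparison with the Ricci-flat models}
At a fiber of type $I_n^*$, Theorem \ref{thm:CVZ} divides the energy $n+6$ as $n+4\cdot\frac32$. Its Eguchi--Hanson spheres have area much smaller than that of a fiber. Lemma \ref{lem:periods} rules this out for (F) and (C), so no ALE space is a bubble of either family. For a general $\omega_0$ the same energy is divided as $(n+4)+2\cdot1$.

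\section{Discussion}\label{sec:disc}
The proof uses complex dimension two through the energy bound \eqref{eq:energy} and Theorem \ref{thm:class}. The local structure of an elliptic fibration at a general point of its discriminant is the same in all dimensions.

\textbf{Question}: Let $X$ be a compact K\"ahler $k$-fold with semiample canonical bundle and Kodaira dimension $k-1$. Are the non-flat singularity models of the flow over a general point of the discriminant the products of $\C^{k-2}$ with the spaces in the Main Theorem?

\appendix
\section{Notes on isotrivial ALG spaces}\label{app}
Let $F$ be as in part (1) of the Main Theorem. Let $k$ be the order of its monodromy, and let $E$ be the elliptic curve whose modulus is the limit of the moduli of the nearby fibers. Put $q=1$ for the starred types and $q=k-1$ for the others. Then $Y_F$ is the relatively minimal smooth model of $(\C\times E)/\Z_k$, where the generator acts by
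\[
(v,w)\mapsto(e^{2\pi i/k}v,\ e^{-2\pi iq/k}w).
\]
Put $s=v^q$. The holomorphic $2$-forms with a simple pole at infinity are the multiples of $ds\wedge dw$. An \emph{ALG metric on $Y_F$} means an ALG instanton with this complex structure and such a form as $\omega_2+i\omega_3$. These metrics were constructed by Hein \cite{He}.

We match the components of the central fiber with those of $F$ by any bijection which preserves intersection numbers and, in type $I_0^*$, the cross-ratio on the double component. Two such bijections differ by an automorphism of $Y_F$ induced by an affine map of $E$. So the following statement shows that $Y(F,\omega_0)$ is well defined. It is close to the uniqueness theorem in \cite{CC3}. We prove it because the asymptotic model is not given to us in advance.

\begin{prop}\label{prop:unique}
Two ALG metrics on $Y_F$ with cohomologous K\"ahler forms $\omega$, $\omega'$ differ by an automorphism of $Y_F$.
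\end{prop}
\begin{proof}
After rescaling $v$, both have holomorphic form $ds\wedge dw$. Let $R$ be the $\omega$-distance from a base point. By \eqref{eq:area}, whose proof applies here, the fibers have bounded diameter. The function $|\partial_w|^2$ is subharmonic and has the same flat average on every smooth fiber. So it is bounded on the end, by the mean value inequality.

The curvature is $O(R^{-2})$, so elliptic estimates in charts give $|\nabla^l\partial_w|=O(R^{-l})$. Hence the $l$-th derivatives of $\omega$ under the translations of $E$ are $O(R^{-l})$. Therefore $\omega$ differs by $O(R^{-l})$, for every $l$, from its average over $E$. The average has the form
\[
\tfrac i2\big(a\,(dw+\phi\,ds)\wedge\overline{(dw+\phi\,ds)}+c\,ds\wedge d\bar s\big).
\]
It is closed, so $a$ is constant and $\phi$ is holomorphic. The fiber area determines $a$, and the volume form gives $ac=1+O(R^{-l})$. In particular $R\asymp|s|$.

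The form $\phi\,ds$ transforms under $\Z_k$ like $dw$. So it has no residue, and it equals $dh$ for a Laurent series $h(v)$ with exponents congruent to $-q$ modulo $k$. Translation by the entire part of $h$ is an automorphism of $Y_F$ which is isotopic to the identity and preserves $ds\wedge dw$. We may thus assume $h=O(|v|^{-q})=O(R^{-1})$. The rapidly decaying remainder has a rapidly decaying primitive, by radial integration. So on the end
\[
\omega=\tfrac i2(a\,dw\wedge d\bar w+a^{-1}ds\wedge d\bar s)+d\alpha,\qquad\alpha=O(R^{-1}),\quad d\alpha=O(R^{-2}).
\]
After another automorphism, the same holds for $\omega'$, with the same $a$.

The form $\omega-\omega'$ is exact on $Y_F$. A global primitive differs from $\alpha-\alpha'$ on the end by a closed form, which does not contribute to the boundary term in Stokes' theorem. Hence
\[
\int_{|s|<R}(\omega-\omega')^2=O(R\cdot R^{-1}\cdot R^{-2})\to0 .
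\]
Since $\omega^2=\omega'^2$, the form $\omega-\omega'$ is anti-self-dual for the K\"ahler metric $\omega+\omega'$. Therefore it vanishes.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AH} M. Atiyah and N. Hitchin, \emph{The geometry and dynamics of magnetic monopoles}, Princeton Univ. Press, 1988.
\bibitem{BZ} R. Bamler and Q. S. Zhang, \emph{Heat kernel and curvature bounds in Ricci flows with bounded scalar curvature}, Adv. Math. 319 (2017).
\bibitem{Ba} S. Bando, \emph{Bubbling out of Einstein manifolds}, Tohoku Math. J. 42 (1990).
\bibitem{BHPV} W. Barth, K. Hulek, C. Peters and A. Van de Ven, \emph{Compact complex surfaces}, 2nd ed., Springer, 2004.
\bibitem{CFG} J. Cheeger, K. Fukaya and M. Gromov, \emph{Nilpotent structures and invariant metrics on collapsed manifolds}, J. Amer. Math. Soc. 5 (1992).
\bibitem{CC1} G. Chen and X. Chen, \emph{Gravitational instantons with faster than quadratic curvature decay (I)}, Acta Math. 227 (2021).
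\bibitem{CC2} G. Chen and X. Chen, \emph{Gravitational instantons with faster than quadratic curvature decay (II)}, J. Reine Angew. Math. 756 (2019).
\bibitem{CC3} G. Chen and X. Chen, \emph{Gravitational instantons with faster than quadratic curvature decay (III)}, Math. Ann. 380 (2021).
\bibitem{CV} G. Chen and J. Viaclovsky, \emph{Gravitational instantons with quadratic volume growth}, arXiv:2110.06498.
\bibitem{CVZ} G. Chen, J. Viaclovsky and R. Zhang, \emph{Collapsing Ricci-flat metrics on elliptic K3 surfaces}, Comm. Anal. Geom. 28 (2020).
\bibitem{CCHZ} C. Cifarelli, R. Conlon, M. Hallgren and J. Zhang, \emph{Finite time singularities of the Ricci flow on compact K\"ahler surfaces are of Type I}, arXiv:2609.16733.
\bibitem{FL} F. T.-H. Fong and J. Liu, \emph{Gromov--Hausdorff convergence of constant scalar curvature K\"ahler metrics near the canonical class}, arXiv:2610.21934.
\bibitem{FZ} F. T.-H. Fong and Y. Zhang, \emph{Local curvature estimates of long-time solutions to the K\"ahler--Ricci flow}, arXiv:1903.05939.
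\bibitem{Fo} L. Foscolo, \emph{ALF gravitational instantons and collapsing Ricci-flat metrics on the K3 surface}, J. Differential Geom. 112 (2019).
\bibitem{Fu1} K. Fukaya, \emph{Collapsing Riemannian manifolds to ones of lower dimensions}, J. Differential Geom. 25 (1987).
\bibitem{Fu2} K. Fukaya, \emph{A boundary of the set of the Riemannian manifolds with bounded curvatures and diameters}, J. Differential Geom. 28 (1988).
\bibitem{GW} M. Gross and P. M. H. Wilson, \emph{Large complex structure limits of K3 surfaces}, J. Differential Geom. 55 (2000).
\bibitem{GJSS} B. Guo, W. Jian, Y. Shi and J. Song, \emph{CscK metrics near the canonical class}, preprint, 2024.
\bibitem{He} H.-J. Hein, \emph{Gravitational instantons from rational elliptic surfaces}, J. Amer. Math. Soc. 25 (2012).
\bibitem{HLT} H.-J. Hein, M.-C. Lee and V. Tosatti, \emph{Collapsing immortal K\"ahler--Ricci flows}, Forum Math. Pi 13 (2025).
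\bibitem{JSS} W. Jian, Y. Shi and J. Song, \emph{A remark on constant scalar curvature K\"ahler metrics on minimal models}, Proc. Amer. Math. Soc. 147 (2019).
\bibitem{Kr} P. B. Kronheimer, \emph{A Torelli-type theorem for gravitational instantons}, J. Differential Geom. 29 (1989).
\bibitem{Le} C. LeBrun, \emph{Complete Ricci-flat K\"ahler metrics on $\C^n$ need not be flat}, Proc. Sympos. Pure Math. 52, Part 2 (1991).
\bibitem{LTZ} M.-C. Lee, V. Tosatti and J. Zhang, \emph{Gromov--Hausdorff limits of immortal K\"ahler--Ricci flows}, arXiv:2602.19913.
\bibitem{Lo} J. Lott, \emph{The collapsing geometry of almost Ricci-flat 4-manifolds}, Comment. Math. Helv. 95 (2020).
\bibitem{Mi} V. Minerbe, \emph{Rigidity for multi-Taub-NUT metrics}, J. Reine Angew. Math. 656 (2011).
\bibitem{OT} Z. Ouyang and G. Tian, \emph{Compactification of metric moduli space of K3 surfaces}, preprint, 2025.
\bibitem{Sen} A. Sen, \emph{A note on enhanced gauge symmetries in M- and string theory}, J. High Energy Phys. 09 (1997).
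\bibitem{ST1} J. Song and G. Tian, \emph{The K\"ahler--Ricci flow on surfaces of positive Kodaira dimension}, Invent. Math. 170 (2007).
\bibitem{ST2} J. Song and G. Tian, \emph{Bounding scalar curvature for global solutions of the K\"ahler--Ricci flow}, Amer. J. Math. 138 (2016).
\bibitem{STZ} J. Song, G. Tian and Z. Zhang, \emph{Collapsing behavior of Ricci-flat K\"ahler metrics and long time solutions of the K\"ahler--Ricci flow}, arXiv:1904.08345.
\bibitem{SZ} S. Sun and R. Zhang, \emph{Collapsing geometry of hyperk\"ahler 4-manifolds and applications}, Acta Math. 232 (2024).
\bibitem{Ta} I. Tazoe, \emph{Bubbling limits of non collapsing polarized K3 surfaces}, preprint, 2025.
\bibitem{TZ} V. Tosatti and Y. Zhang, \emph{Infinite-time singularities of the K\"ahler--Ricci flow}, Geom. Topol. 19 (2015).
\bibitem{Wa} B. Wang, \emph{On the conditions to extend Ricci flow (II)}, Int. Math. Res. Not. (2012).
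\bibitem{XZ} T. Xu and Z. Zhang, \emph{Collapsed finite time singularities of the K\"ahler--Ricci flow on complex surfaces are of Type I}, arXiv:2609.18834.
\end{thebibliography}

\end{document}
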